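\documentclass[11pt]{article}
\usepackage[a4paper,width=147mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,parskip,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem*{mainthm}{Theorem~\ref{thm:main}}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cR}{\mathcal R}
\newcommand{\bh}{\mathbf h}
\newcommand{\bv}{\mathbf v}
\newcommand{\til}{\widetilde}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}
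\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Coind}{Coind}

\title{The twisted Singer conjecture for hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The twisted Singer conjecture predicts that the twisted $L^2$-Betti numbers of a closed aspherical $(2n+1)$-manifold are concentrated in degree $n$. Chen proved it for closed congruence arithmetic hyperbolic manifolds of simplest type. We prove it for all hyperbolic manifolds of finite volume, along with its analog in even dimensions, and deduce it for closed odd-dimensional locally symmetric manifolds of noncompact type. The main step is to show that the $L^2$-Betti numbers of every discrete group of isometries of $\HH^d$ vanish above degree $d/2$, as predicted by the action dimension conjecture of Davis and Okun.
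\end{abstract}

\section{Introduction}

For a closed aspherical manifold $M$ of odd dimension, the Singer conjecture predicts that all $L^2$-Betti numbers are zero. Finer information is carried by the \emph{twisted} $L^2$-Betti numbers of Friedl and L\"uck~\cite{friedl-lueck}. For $M$ aspherical and $0\ne\phi\in H^1(M;\ZZ)=\Hom(\pi_1M,\ZZ)$, they are given by
\[
 b_i^{(2)}(\til M;\phi)=[\ZZ:\operatorname{im}\phi]\cdot b_i^{(2)}(\ker\phi),
\]
and their alternating sum is denoted by $\chi^{(2)}(\til M;\phi)$. Chen proposed the following.

\begin{conj}[{\cite[Conjecture~1.2]{chen}}]\label{conj}
If $M$ is a closed aspherical manifold of dimension $2n+1$, then $b_i^{(2)}(\til M;-)$ vanishes for $i\ne n$, and $(-1)^n\chi^{(2)}(\til M;-)=b_n^{(2)}(\til M;-)$ is a seminorm.
\end{conj}

The main result of that paper~\cite[Theorem~1.5]{chen} confirms the conjecture for closed congruence arithmetic hyperbolic manifolds of simplest type. The proof needs the first cohomology to be spanned by totally geodesic hypersurfaces, whereas a general hyperbolic manifold may contain none. We remove all arithmetic hypotheses, and we also allow cusps and even dimensions.

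\begin{thm}\label{thm:main}
Let $M$ be a complete hyperbolic manifold of finite volume and dimension $d\ge3$, and let $n=\lfloor d/2\rfloor$. Then $b_i^{(2)}(\til M;\phi)=0$ for all $i\ne n$ and all nonzero $\phi\in H^1(M;\ZZ)$. If $d$ is odd, then $(-1)^n\chi^{(2)}(\til M;-)=b_n^{(2)}(\til M;-)$ is a polyhedral seminorm.
\end{thm}

\begin{cor}\label{cor:symmetric}
Conjecture~\ref{conj} holds for every closed locally symmetric manifold of noncompact type and odd dimension.
\end{cor}

Theorem~\ref{thm:main} follows by duality from a statement about arbitrary discrete groups, which need not be finitely generated or contained in a lattice.

\begin{thm}\label{thm:discrete}
Let $d\ge2$ and let $K$ be a discrete subgroup of $\Isom(\HH^d)$.
\begin{enumerate}[label=(\arabic*)]
\item If $k>d/2$, then $b_k^{(2)}(K)=0$.
\item If $k=d/2$ and $\Lambda$ is a discrete subgroup containing $K$, then the kernel of $H_k(K;\cU(K))\to H_k(\Lambda;\cU(\Lambda))$ has dimension zero over $\cU(K)$.
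\end{enumerate}
\end{thm}

Here $\cU$ denotes the algebra of affiliated operators. Davis and Okun conjectured that the vanishing in~(1) holds whenever $K$ acts properly on a contractible $d$-manifold~\cite[Conjecture~8.9.1]{davis-okun}; see~\cite{os-hier} for the relation with the Singer conjecture. Thus (1) settles their conjecture for isometric actions on real hyperbolic space.

To prove Theorem~\ref{thm:discrete}, we study a single cubulated lattice in each dimension, and compare $K$ with a random translate of it. What we need about this lattice comes from the next result. A subgroup of $\pi_1X$ is called \emph{convex} if it acts cocompactly on a nonempty convex subcomplex of $\til X$.

\begin{thm}\label{thm:special}
Let $X$ be a compact connected special cube complex and let $n\ge0$. Suppose that $b_k^{(2)}(A)=0$ for all $k>n$ and all convex subgroups $A\le\pi_1X$. Then a finite-index subgroup of $\pi_1X$ has an epimorphism onto some $\ZZ^r$ whose kernel $N$ satisfies $\cd_\QQ N\le n$ and is an increasing union of convex subgroups.
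\end{thm}

\subsection{Earlier work}
The seminorm property is not new: once the vanishing is known, it follows from the theorem of Chen~\cite{chen} and of Jaikin-Zapirain, Kudlinska and S\'anchez-Peralta~\cite{jks}, together with~\cite{farkas-linnell}.

The closest precedent for Theorem~\ref{thm:special} is Fisher's theorem~\cite{fisher}, extended in~\cite{fisher-sp}, which lowers the cohomological dimension by one when the top $L^2$-Betti number vanishes. We use his method of Novikov cohomology (see also~\cite{fik}) and show that it can be iterated. That method rests on Kielak's theorem that the Linnell skew field of a RFRS group is covered by Novikov rings of finite-index subgroups~\cite{kielak}. We need to choose the characters among combinations of hyperplanes, so we prove a suitable version, using the leading-term ideas of Kielak and of Okun and Schreve~\cite{os-orders}. Our tower of covers is a variant of Agol's~\cite{agol}. Lemma~\ref{lem:convex} is a form of the classical decay estimate for convex cocompact groups (compare~\cite{mazzeo-phillips}), and the passage from one lattice to all discrete groups is inspired by Gaboriau's work on measure equivalence~\cite{gaboriau}.

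\subsection{Structure of the paper}
Section~\ref{sec:prelim} collects background on $L^2$-homology. Section~\ref{sec:novikov} contains the version of Kielak's theorem, which is used in Section~\ref{sec:kernel} to prove Theorem~\ref{thm:special}. We prove Theorem~\ref{thm:discrete} in Section~\ref{sec:discrete}, and Theorem~\ref{thm:main} and its corollary in Section~\ref{sec:duality}.

\section{Preliminaries}\label{sec:prelim}

Our reference for the standard facts in this section is~\cite[Chapters~6, 8 and~10]{lueck}. Chain complexes consist of left modules, and matrices act on the right.

\subsection{Affiliated operators and skew fields}
For a countable group $F$ we have $\cN(F)\subseteq\ell^2F\subseteq\cU(F)$, where $\cN(F)$ is the group von Neumann algebra and $\cU(F)$ is its two-sided Ore localization. In particular, finitely many elements of $\cU(F)$ can be moved into $\cN(F)$ by multiplying by a unit, on either side. By definition, $b_k^{(2)}(F)=\dim_{\cU(F)}H_k(F;\cU(F))$. If $H\le F$, then $\cU(H)\subseteq\cU(F)$, and the sum of the subspaces $\cU(H)g$ over the cosets $Hg$ is direct, as one sees by clearing denominators.

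A torsion-free group $F$ satisfies the \emph{Atiyah conjecture} (over $\QQ$) if the division closure $\cD(F)$ of $\QQ F$ in $\cU(F)$ is a skew field. This property passes to subgroups and has the following consequences.
\begin{enumerate}[label=(D\arabic*)]
\item $H_k(F;\cU(F))=\cU(F)\otimes_{\cD(F)}H_k(F;\cD(F))$, and $b_k^{(2)}(F)$ is the dimension of $H_k(F;\cD(F))$.
\item If $H$ is normal of finite index, then $\cD(F)=\bigoplus_{Hg}\cD(H)g$.
\item If $F/H\cong\ZZ^r$, then $\bigoplus_{Hg}\cD(H)g$ is a two-sided Ore domain with skew field of fractions $\cD(F)$. As localization is exact, $b_k^{(2)}(H)=0$ implies $b_k^{(2)}(F)=0$.
\item If $F$ is an increasing union of subgroups $A_j$, then $\cD(F)=\bigcup_j\cD(A_j)$, and so $H_k(F;\cD(F))=\varinjlim H_k(A_j;\cD(A_j))$.
\end{enumerate}
The Atiyah conjecture holds for right-angled Artin groups~\cite{los}. It also holds for subgroups of the principal congruence subgroup of $\mathrm{GL}_m(\ZZ_p)$, $p$ odd~\cite[Theorem~1.1]{farkas-linnell}. A finitely generated linear group in characteristic zero embeds in some such $\mathrm{GL}_m(\ZZ_p)$ by~\cite{cassels}, and so it virtually satisfies the conjecture.

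\begin{thm}[{\cite[Corollary~3.2]{chen}, \cite[Theorem~1.2]{jks}}]\label{thm:seminorm}
Let $M$ be a compact aspherical $L^2$-acyclic manifold whose fundamental group virtually satisfies the Atiyah conjecture. Then each $b_k^{(2)}(\til M;-)$ extends to a polyhedral seminorm on $H^1(M;\RR)$.
\end{thm}

The cited statements do not contain the word ``virtually''. It can be added because passing to a finite cover multiplies the twisted $L^2$-Betti numbers by the degree.

\subsection{Square-summable chains}
Let $G=\Isom(\HH^d)$, fix $o\in\HH^d$, and give $G$ the left-invariant pseudometric $\dist(g,g')=\dist(go,g'o)$. Let $P$ be a left coset of a discrete subgroup. Balls of a given radius contain a bounded number of points of $P$. Let $C_*(P)$ be the chain complex with basis $P^{k+1}$ in degree $k$ and the usual boundary map, and let $E_k(P,R)\subseteq P^{k+1}$ consist of the tuples of diameter at most $R$. We refer to the entries of a tuple as its vertices. Coefficients are rational, and are extended to $\mathbb C$ when needed.

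A linear map from the span of a subset of $E_k(P,R)$ to $C_l(P')$ is \emph{local} if it sends each tuple $\sigma$ to a chain of bounded $\ell^1$-norm with vertices at bounded distance from $\sigma$. Its matrix has bounded entries, and boundedly many nonzero entries in each row and column. Hence it extends to a bounded operator with values in some $\ell^2E_l(P',R')$.

For a discrete subgroup $\Lambda$, the complex $C_*(\Lambda)$ is a free resolution of $\QQ$, and each $E_k(\Lambda,R)$ consists of finitely many orbits. A cycle in $\ell^2E_k(\Lambda,R)$ is \emph{null in $\Lambda$} if it lies in the closure of $\partial\,\ell^2E_{k+1}(\Lambda,R')$ for some $R'$. This happens exactly when its class in $H_k(\Lambda;\cU(\Lambda))$ is zero, since both conditions say that the cycle is fixed by the range projection of one of these boundary operators. Every class in $H_k(\Lambda;\cU(\Lambda))$ is represented by an $\ell^2$-cycle after multiplication by a unit.

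\section{Novikov rings along a flag}\label{sec:novikov}

In this section, $F$ is a countable torsion-free group satisfying the Atiyah conjecture. It need not be finitely generated.

\subsection{Heights and valuations}
Order $\ZZ^m$ lexicographically. A \emph{height} is a function $h\colon F\to\ZZ^m$ for which there are a finite-index normal subgroup $F'$ and a homomorphism $\psi\colon F'\to\ZZ^m$ with
\[
 h(ag)=\psi(a)+h(g)\qquad(a\in F',\ g\in F).
\]
Put $L=\ker\psi$ and
\[
 S=\bigoplus_{La\subseteq F'}\cD(L)a,\qquad W=\bigoplus_{Lg\subseteq F}\cD(L)g.
\]
Then $S$ is a domain graded by $\psi$, and $W$ is a free $S$-module graded by $h$. Write $\ord$ for the least degree occurring in an element, with $\ord0=\infty$. By (D2) and (D3), each $y\in\cD(F)$ has the form $p^{-1}q$ with $0\ne p\in S$ and $q\in W$. We set
\[
 v_h(y)=\ord q-\ord p.
\]
This is well defined by the Ore condition. It does not depend on $F'$: shrinking $F'$ shrinks $S$, and by (D2) it leaves $W$ and its grading unchanged.

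The same construction for the height $\psi$ on $F'$ gives a valuation $v_\psi$ on $\cD(F')$. If $g$ runs over coset representatives of $F'$ and $y_g\in\cD(F')$, then taking a common denominator gives
\begin{equation}\label{eq:min}
 v_h\Big(\sum_gy_gg\Big)=\min_g\big(v_\psi(y_g)+h(g)\big).
\end{equation}
If $\theta\colon\ZZ^m\to\ZZ^{m'}$ is linear, then elements of $S$ or $W$ that are homogeneous of degree $u$ for $h$ are homogeneous of degree $\theta(u)$ for $\theta\circ h$. Therefore
\begin{equation}\label{eq:theta}
 v_{\theta\circ h}(y)=\theta(v_h(y))
\end{equation}
whenever $\theta$ is weakly increasing on the finitely many degrees occurring in $p$ and $q$. This always applies to the projection onto an initial segment of the coordinates. For fixed $y$, it also applies to $\theta_T(u_0,\dots,u_i)=\sum_jT^{i-j}u_j$ when $T$ is large.

For $m=1$, the function $v_h$ defines a metric topology on $\cD(F)$. By~\eqref{eq:min}, all left $\cD(F')$-linear endomorphisms are continuous, and the closure of $\QQ F$ is
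\[
 \cR_h=\bigoplus_{F'g}\cR_\psi\,g,
\]
where $\cR_\psi$ is the closure of $\QQ F'$ in $\cD(F')$. The ring $\cR_\psi$ embeds in the completion of $\QQ F'$ with respect to $v_\psi$, which is the \emph{Novikov ring} $\widehat{\QQ F'}{}^{\psi}$.

\subsection{Flags of characters}
\begin{defin}
A \emph{flag} on $F$ consists of finite-index normal subgroups $F=F_0\ge F_1\ge\cdots$ and homomorphisms $\psi_j\colon F_j\to\ZZ$ such that the subgroups $L_0=F$, $L_{j+1}=L_j\cap\ker\psi_j$ have two properties: $L_j\le F_j$ for all $j$, and each nontrivial conjugacy class of $F$ is disjoint from some $L_j$.
\end{defin}

Given a flag, define $\psi_{i,T}=\sum_{j\le i}T^{i-j}\psi_j\colon F_i\to\ZZ$. A statement about $(i,T)$ holds \emph{eventually} if, for every sufficiently large $i$, it holds for all integers $T$ beyond a bound depending on $i$. Finitely many such statements eventually hold together. If $F\ne1$, then some $\psi_j$ is nonzero, so eventually $\psi_{i,T}\ne0$.

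\begin{prop}\label{prop:novikov}
Let $x\in\cD(F)$, and regard right multiplication by $x$ as a matrix over $\cD(F_i)$, in a basis of coset representatives. Eventually, its entries lie in $\cR_{\psi_{i,T}}$.
\end{prop}
\begin{proof}
Choose heights $h_j\colon F\to\ZZ$ associated with $\psi_j$ on $F_j$. Put $\bh_i=(h_0,\dots,h_i)$ and $h_{i,T}=\theta_T\circ\bh_i$, and abbreviate $\bv_i=v_{\bh_i}$, $v_{i,T}=v_{h_{i,T}}$ and $\cR_{i,T}=\cR_{h_{i,T}}$. Call $x$ \emph{good} if eventually $\cR_{i,T}\,x\subseteq\cR_{i,T}$. We must show that all elements are good. The good elements form a ring containing $\QQ F$, so it suffices to prove that the inverse of a good $x\ne0$ is good.

We first make an observation. Suppose that $u=(u_0,\dots,u_m)\colon F\to\ZZ^{m+1}$ satisfies $u_j(ag)=\psi_j(a)+u_j(g)$ for $a\in F_j$ and all $j\le m$. Then, for $a,g\in F$,
\begin{equation}\label{eq:separate}
 u(ag)=u(g)\quad\Longrightarrow\quad a\in L_{m+1}.
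\end{equation}
Indeed, if $a\in L_j$, then $a\in F_j$, so $\psi_j(a)=0$ and $a\in L_{j+1}$. This applies to $\bh_m$, and by \eqref{eq:min} and \eqref{eq:theta} it also applies to $g\mapsto\bv_m(gx)$.

\emph{Step 1: the leading part of $gx$ is a finite sum.} Fix $i$ such that $x$ preserves $\cR_{i,T}$ for all large $T$. Let $g\in F$ and write $gx=p^{-1}q$ as in the definition of $\bv_i$. Let $p_0,q_0$ be the lowest homogeneous parts of $p,q$ for $\bh_i$. For large $T$, they are also the lowest parts for $h_{i,T}$, and there is $f\in\QQ F$ with $v_{i,T}(gx-f)>v_{i,T}(gx)$. Then $q$ and $pf$ have the same lowest part for $h_{i,T}$. That is, $q_0=p_0f_g$, where $f_g\in\QQ F$ is the lowest part of $f$. It follows that $f_g$ is homogeneous for $\bh_i$, and the identity $q-pf_g=(q-q_0)-(p-p_0)f_g$ gives
\[
 \bv_i(gx-f_g)>\bv_i(gx)=\bv_i(f_g).
\]
Make this choice on coset representatives of $F_i$, and extend it by $f_{ag}=af_g$ for $a\in F_i$.

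\emph{Step 2: the leading terms define a permutation of $F$.} As $g$ varies, the quotients $b'b^{-1}$ of distinct elements in the support of $f_g$ lie in finitely many nontrivial conjugacy classes. Let $m\ge i$ be any index for which $L_{m+1}$ avoids these classes. By~\eqref{eq:separate}, $\bh_m$ is injective on the support of each $f_g$. Let $c_g\mu(g)$ be the term of $f_g$ on which it is least, where $c_g\in\QQ^\times$ and $\mu(g)\in F$. Then
\begin{equation}\label{eq:leading}
 \bv_m\big(gx-c_g\mu(g)\big)>\bh_m(\mu(g))=\bv_m(gx).
\end{equation}
Moreover, $c_{ag}=c_g$ and $\mu(ag)=a\mu(g)$ for $a\in F_m$.

If $\mu(ag)=\mu(g)$ for some $a\in F$, then $\bv_m(agx)=\bv_m(gx)$. By~\eqref{eq:separate} we get $a\in L_{m+1}\le F_m$, and then equivariance forces $a=1$. Thus $\mu$ is an injective equivariant self-map of an $F_m$-set with finitely many orbits. It is therefore bijective.

\emph{Step 3: inversion.} Take $T$ so large that $x$ preserves $\cR=\cR_{m,T}$ and that \eqref{eq:leading} holds with $v=v_{m,T}$ and $h_{m,T}$ in place of $\bv_m$ and $\bh_m$. This is possible by~\eqref{eq:theta}, since only coset representatives of $F_m$ need to be checked. Let $\Theta$ be the left $\cD(F_m)$-linear automorphism of $\cD(F)$ with $\Theta(\mu(g))=c_g^{-1}g$, and let $\Phi(y)=\Theta(y)x$. Both $\Theta$ and $\Phi$ are automorphisms of $\cD(F)$ mapping $\cR$ into itself. By \eqref{eq:leading} and \eqref{eq:min}, we have $v(y-\Phi(y))\ge v(y)+1$ for all $y$. Hence
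\[
 \Phi^{-1}(y)-\sum_{j<J}(1-\Phi)^j(y)=(1-\Phi)^J\Phi^{-1}(y)\longrightarrow0\qquad(J\to\infty).
\]
Since $\cR$ is closed, it is preserved by $\Phi^{-1}$, and thus by $y\mapsto yx^{-1}=\Theta(\Phi^{-1}(y))$. As $m$ was any sufficiently large index, $x^{-1}$ is good.
\end{proof}

\section{Cohomological dimension of the kernel}\label{sec:kernel}

Let $X$ and $n$ be as in Theorem~\ref{thm:special}, and put $\Gamma=\pi_1X$. We take \emph{special} to mean that $X$ has a local isometry to the Salvetti complex of a right-angled Artin group~\cite{hw08}. In particular, $\Gamma$ satisfies the Atiyah conjecture. The edges of $X$ and of its covers inherit orientations and labels, which agree on parallel edges. Two edges spanning a square have distinct commuting labels, and a combinatorial geodesic in $\til X$ spells a geodesic word.

\subsection{A tower of covers}
Set $\Gamma_0=\Gamma$. Given $\Gamma_i$, let $X_i=\til X/\Gamma_i$, and let $\alpha_i\colon\Gamma_i\to\ZZ^{r_i}$ record the intersection numbers of a loop with the $r_i$ hyperplanes of $X_i$. Define
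\[
 N_i=\ker\alpha_i,\qquad\Gamma_{i+1}=\ker(\alpha_i\bmod2).
\]
These subgroups are normal in $\Gamma$, since deck transformations permute hyperplanes. On $\Gamma_{i+1}$, each coordinate of $\alpha_i$ is a sum of coordinates of $\alpha_{i+1}$. Hence $N_{i+1}\le N_i\le\Gamma_{i+1}$.

\begin{lemma}\label{lem:tower}
Each $N_i$ is an increasing union of convex subgroups, and $\bigcap_iN_i=1$.
\end{lemma}
\begin{proof}
Counting signed crossings from a base vertex defines a proper cubical map $\til X/N_i\to\RR^{r_i}$. The preimage of the box $[-m,m]^{r_i}$, with $m$ an integer, is a compact subcomplex. It is locally convex, because it contains a cube as soon as it contains all the edges at one corner of that cube. The fundamental groups of the components containing the base vertex are therefore convex subgroups, and they exhaust $N_i$.

Now let $e_1,\dots,e_m$ be the edges of a combinatorial geodesic in $\til X$. We claim that $e_p$ and $e_q$ are dual to different hyperplanes of $X_i$ whenever $0<q-p\le i$. This shows that a nontrivial element represented by a geodesic of length $m$ is not in $N_m$.

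We use induction on $i$, the case $i=0$ being empty. Suppose that $e_p,e_q$ are dual to the same hyperplane $H$ of $X_i$, with label $\mathsf s$. Form a loop in $X_i$ as follows. Traverse $e_p,\dots,e_{q-1}$, then traverse $e_q$ if this is needed to reach the side of $H$ on which $e_p$ starts, and return along a path parallel to $H$. The labels on the return path differ from $\mathsf s$ and commute with it. By the definition of $\Gamma_i$, this loop crosses every hyperplane of $X_{i-1}$ an even number of times.

If the label of some $e_j$ with $p<j<q$ equals $\mathsf s$ or fails to commute with $\mathsf s$, then by induction the hyperplane of $X_{i-1}$ dual to $e_j$ is crossed exactly once. Otherwise, since the word is geodesic, $e_p$ and $e_q$ cross $H$ in the same direction. Then $e_q$ is not traversed, and $e_p$ is the only edge of the loop labelled $\mathsf s$. Both cases are contradictory.
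\end{proof}

Call a subgroup $F\le\Gamma$ \emph{admissible} if it contains some $N_i$. By hypothesis and (D4), $b_k^{(2)}(N_i)=0$ for $k>n$. Applying (D3) to $F\cap\Gamma_i$, and then (D2), we obtain
\begin{equation}\label{eq:admissible}
 H_k(F;\cD(F))=0\qquad\text{for $F$ admissible and $k>n$}.
\end{equation}
If $F\ne1$ is admissible, list the coordinates of $\alpha_0$, then those of $\alpha_1$, and so on, restricting those of $\alpha_i$ to $F\cap\Gamma_i$. After the coordinates of $\alpha_i$ have been listed, the subgroup $L_j$ equals $F\cap N_i$. By Lemma~\ref{lem:tower} and the inclusions $N_i\le\Gamma_{i+1}$, this is a flag on $F$, which we call the \emph{hyperplane flag}. All the kernels $\ker\psi_{i,T}$ are again admissible. This is what allows us to iterate.

\subsection{Lowering the dimension}
The kernels need not be finitely generated, so we keep track of finiteness only in high degrees, in the manner of Brown's criterion~\cite{brown}. Call $F$ \emph{finitary} if $H^k(F;-)$ commutes with direct limits of $\QQ F$-modules for every $k>n$. By Shapiro's lemma, this passes to subgroups of finite index. For a subcomplex $Y\subseteq\til X/F$, let $C_*[Y]$ be the cellular $\QQ F$-chain complex of its preimage in $\til X$.

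\begin{lemma}\label{lem:detect}
If $F\le\Gamma$ is finitary and $k>n$, there is a finite subcomplex $Y\subseteq\til X/F$ such that $H^k(F;B)\to H^k(Y;B)$ is injective for every $\QQ F$-module $B$.
\end{lemma}
\begin{proof}
Write $C_*=C_*[\til X/F]$. The module $Q=C_k/\partial C_{k+1}$ is the direct limit of the modules $Q_Y=C_k[Y]/\partial C_{k+1}[Y]$ over finite $Y$. The projection $C_k\to Q$ defines a class $u\in H^k(F;Q)$, which must come from $H^k(F;Q_Y)$ for some $Y$. A class in $H^k(F;B)$ that restricts to zero on $Y$ is represented by a cocycle vanishing on $C_k[Y]$. It is thus the image of $u$ under a map $Q\to B$ whose composite with $Q_Y\to Q$ is zero. So the class is zero.
\end{proof}

\begin{prop}\label{prop:drop}
Let $F$ be admissible and finitary, with $m=\cd_\QQ F>n$. Then $F$ has an admissible finitary subgroup $F''$ with $\cd_\QQ F''<m$.
\end{prop}
\begin{proof}
Choose $Y$ as in Lemma~\ref{lem:detect}, simultaneously for $n<k\le m$. By~\eqref{eq:admissible}, there is a finite subcomplex $Y'\supseteq Y$ such that $H_k(Y;\cD(F))\to H_k(Y';\cD(F))$ is zero in these degrees. Since $\cD(F)$ is a skew field, the inclusion $\iota\colon\cD(F)\otimes C_k[Y]\to\cD(F)\otimes C_k[Y']$ can then be written as
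\begin{equation}\label{eq:homotopy}
 \iota=\partial\circ s+s'\circ\partial
\end{equation}
for some $\cD(F)$-linear maps $s,s'$ raising degree by one.

Apply Proposition~\ref{prop:novikov} to the finitely many entries of these maps, both for the hyperplane flag $(\psi_j)$ and for the flag $(-\psi_j)$. We obtain $F'=F_i$ and $\psi=\psi_{i,T}\ne0$ such that the matrices of $s,s'$ over $\cD(F')$ have entries in $\cR_\psi\cap\cR_{-\psi}$. Thus, regarding the complexes as $\QQ F'$-complexes, we have an identity~\eqref{eq:homotopy} over each of the rings $\widehat{\QQ F'}{}^{\pm\psi}$.

Let $\widehat B$ be a module over either ring, and let $n<k\le m$. By~\eqref{eq:homotopy}, every class in $H^k(F';\widehat B)$ restricts to zero on the preimage of $Y$ in $\til X/F'$. On the other hand, this restriction is injective, by Lemma~\ref{lem:detect} applied to $\Coind_{F'}^F\widehat B$. Therefore $H^k(F';\widehat B)=0$ for all $k>n$.

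Let $F''=\ker\psi$, which is admissible, and let $t\in F'$ map to the positive generator of $\psi(F')$. For a $\QQ F''$-module $B$, the induced and coinduced $\QQ F'$-modules are $\bigoplus_jt^j\otimes B$ and $\prod_jt^j\otimes B$. Let $B^+$ and $B^-$ consist of the elements of the product whose support is bounded below and above, respectively. They are modules over the two Novikov rings, and there is a natural exact sequence
\[
 0\to\Ind B\to B^+\oplus B^-\to\Coind B\to0.
\]
With Shapiro's lemma, this gives natural isomorphisms
\[
 H^k(F'';B)\cong H^{k+1}(F';\Ind B)\qquad(k>n).
\]
The right-hand side commutes with direct limits in $B$, and vanishes for $k\ge m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:special}]
The group $\Gamma$ is admissible and has a finite classifying space. Applying Proposition~\ref{prop:drop} finitely many times, we reach an admissible subgroup with $\cd_\QQ\le n$. It contains some $N_i$. The epimorphism $\Gamma_i\to\alpha_i(\Gamma_i)$ has the required properties, by Lemma~\ref{lem:tower}.
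\end{proof}

\begin{remark}\label{rem:converse}
Conversely, suppose that $N$ is as in the conclusion of Theorem~\ref{thm:special}. For any subgroup $A\le\pi_1X$ we have $\cd_\QQ(A\cap N)\le n$, so (D3) and (D2) give $b_k^{(2)}(A)=0$ for $k>n$. Thus the hypothesis is necessary, and it propagates from convex subgroups to all subgroups.
\end{remark}

\section{Discrete groups of hyperbolic isometries}\label{sec:discrete}

We return to $G=\Isom(\HH^d)$, with $d\ge2$.

\subsection{Quasiconvex subgroups}
The threshold $d/2$ comes from the following estimate.

\begin{lemma}\label{lem:convex}
Let $\Gamma<G$ be a torsion-free cocompact lattice, let $A\le\Gamma$ be quasiconvex, and let $k\ge d/2$. Then $H_k(A;\cU(A))\to H_k(\Gamma;\cU(\Gamma))$ is injective.
\end{lemma}
\begin{proof}
The group $A$ acts cocompactly on the closed convex hull $Y$ of $Ao$. Let $\pr\colon\HH^d\to Y$ be the nearest-point projection and let $\delta(x)=\dist(x,Y)$. The projection of the unit ball about $x$ has diameter $O(e^{-\delta(x)})$.

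Take an equivariant partition of unity $(\rho_a)_{a\in A}$ on $Y$ by compactly supported Lipschitz functions. Let $\lambda_a$ be the convolution of $\rho_a\circ\pr$ with a fixed smooth radial probability kernel supported in the unit ball. Then $(\lambda_a)$ is a smooth equivariant partition of unity on $\HH^d$, with $|\mathrm d\lambda_a(x)|=O(e^{-\delta(x)})$. On the support of $\lambda_a$, the point $\pr(x)$ is at bounded distance from $ao$.

For $\sigma\in\Gamma^{l+1}$, let $[\sigma]$ be the straight simplex spanned by the corresponding translates of $o$, parametrized barycentrically in the hyperboloid model. Define $\Psi\colon C_*(\Gamma)\to C_*(A)$, with complex coefficients, by
\[
 \Psi(\sigma)=\sum_{a_0,\dots,a_l\in A}\Big(\int_{[\sigma]}\lambda_{a_0}\,\mathrm d\lambda_{a_1}\wedge\dots\wedge\mathrm d\lambda_{a_l}\Big)\,(a_0,\dots,a_l).
\]
By Stokes' theorem and the identity $\sum_a\lambda_a=1$, this is an $A$-equivariant chain map preserving the augmentation.

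Fix $R$ and $l\ge d/2$. Let $\sigma\in E_l(\Gamma,R)$ have first vertex $\gamma$, and let $\Psi_{\sigma\tau}$ be the coefficient of $\tau$ in $\Psi(\sigma)$. It is $O(e^{-l\delta(\gamma o)})$, and it vanishes unless all vertices of $\tau$ move $o$ to within a bounded distance of $\pr(\gamma o)$. So each $\Psi(\sigma)$ involves boundedly many tuples, all of bounded diameter. If $\Psi_{\sigma\tau}\ne0$ and $\tau$ has first vertex $a$, then $\delta(\gamma o)\ge\dist(\gamma,a)-O(1)$. Hence, uniformly in $\tau$,
\[
 \sum_\sigma|\Psi_{\sigma\tau}|^2\le C\sum_{\gamma\in\Gamma}e^{-2l\dist(\gamma,1)}<\infty,
\]
because balls in $\HH^d$ have exponential growth rate $d-1<2l$. By Cauchy--Schwarz, $|(\Psi z)(\tau)|^2$ is at most a constant times the sum of $|z(\sigma)|^2$ over those $\sigma$ with $\Psi_{\sigma\tau}\ne0$. Summing over $\tau$, we see that $\Psi$ is bounded from $\ell^2E_l(\Gamma,R)$ to some $\ell^2E_l(A,R')$.

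Now let $z\in\ell^2E_k(A,R)$ be a cycle that is null in $\Gamma$. By boundedness in degrees $k$ and $k+1$, the cycle $\Psi z$ is null in $A$. The restriction of $\Psi$ to the free resolution $C_*(A)$ is equivariantly chain homotopic to the identity, so $z$ is null in $A$ as well.
\end{proof}

\subsection{Filling cycles in one lattice}
By Haglund and Wise~\cite{hw12} (see also~\cite{bhw}), a cocompact arithmetic lattice of simplest type is virtually the fundamental group of a compact special cube complex. Such lattices exist for every $d\ge2$. Convex subgroups are quasiconvex, and the $L^2$-Betti numbers of a cocompact lattice vanish outside degree $d/2$~\cite{dodziuk}. By Lemma~\ref{lem:convex} and (D1), Theorem~\ref{thm:special} applies with $n=\lfloor d/2\rfloor$.

We may therefore fix a torsion-free cocompact lattice $\Gamma<G$ satisfying the Atiyah conjecture, and an epimorphism $\alpha\colon\Gamma\to\ZZ^r$, such that $N=\ker\alpha$ has $\cd_\QQ N\le n$ and is an increasing union of quasiconvex subgroups. As $C_*(\Gamma)$ is a free $\QQ N$-resolution of $\QQ$, there is a $\QQ N$-linear map $s$ of degree one with $\partial s+s\partial=1$ in degrees greater than $n$. In particular,
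\begin{equation}\label{eq:split}
 \partial s\partial=\partial\quad\text{on }C_{k+1}(\Gamma),\qquad k\ge n.
\end{equation}

The map $s$ need not be local, since $N$ has infinite index. To remedy this, choose an integer $m\ge1$ and give $\gamma\in\Gamma$ the \emph{colour} $\lfloor\alpha(\gamma)/m\rfloor\in\ZZ^r$. The finite-index normal subgroup $\Gamma(m)=\alpha^{-1}(m\ZZ^r)$ permutes the colours transitively, with stabilizer $N$. Let $s_m$ be the $\Gamma(m)$-equivariant map, defined on monochromatic tuples, that agrees with $s$ on tuples of colour $0$. It is local on the monochromatic tuples of each $E_k(\Gamma,R)$, since these form finitely many orbits.

Call $\gamma$ \emph{$w$-deep} if every $\gamma'$ with $\|\alpha(\gamma')-\alpha(\gamma)\|_\infty\le w$ has the same colour as $\gamma$.

\begin{lemma}\label{lem:fill}
For $k\ge d/2$ and $R>0$, there is an integer $w$ such that the following holds for every $m$. Let $z\in\ell^2E_k(\Gamma,R)$ be a cycle, assumed null in $\Gamma$ if $k=d/2$. If all vertices occurring in $z$ are $w$-deep, then $z=\partial s_mz$.
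\end{lemma}
\begin{proof}
Take $w$ at least as large as the diameter of $\alpha(\sigma)$ for all $\sigma\in E_k(\Gamma,R)$. Then $z$ is an orthogonal sum of cycles $z_a$, one for each colour $a$. By equivariance and continuity, it suffices to prove $z_0=\partial sz_0$. The cycle $z_0$ is supported on finitely many $N$-orbits, so it lies in $\cU(N)\otimes_{\QQ N}C_k(\Gamma)$. By~\eqref{eq:split}, we only need its class in $H_k(N;\cU(N))$ to vanish. If $k>d/2$, this follows from $\cd_\QQ N\le n<k$.

Let $k=d/2$, and put $S=\bigoplus_{N\gamma}\cD(N)\gamma$. Choose a $\QQ\Gamma$-linear cocycle $c\colon C_k(\Gamma)\to\cD(\Gamma)^b$ that induces an isomorphism $H_k(\Gamma;\cD(\Gamma))\cong\cD(\Gamma)^b$. Since $\Gamma$ has a finite classifying space, we may take $c$ to factor through a finitely generated module. After multiplying on the right by a common denominator, we may assume by (D3) that $c$ takes values in $S^b$. Likewise, there is a unit $e\in\cU(N)$ such that $c(\cdot)e$ takes values in $\big(\bigoplus_{\gamma N}\gamma\,\cN(N)\big)^b$.

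By (D4), (D1) and Lemma~\ref{lem:convex}, the map $H_k(N;\cD(N))\to H_k(\Gamma;\cD(\Gamma))$ is injective. Thus $c$ embeds $H_k(N;\cD(N))$ in $S^b$. Tensoring with $\cU(N)$ over the skew field $\cD(N)$, we find that $c$ embeds $H_k(N;\cU(N))$ in $\big(\bigoplus_{N\gamma}\cU(N)\gamma\big)^b\subseteq\cU(\Gamma)^b$. It remains to show that $c(z_0)=0$.

The map $c(\cdot)e$ is a bounded equivariant operator $\ell^2E_k(\Gamma,R)\to(\ell^2\Gamma)^b$, and it sends each tuple to a vector supported on finitely many cosets of $N$. Enlarge $w$, independently of $m$, so that the image of a tuple with first vertex $\gamma$ is supported where $\|\alpha-\alpha(\gamma)\|_\infty\le w$. Then $c(z_a)e$ is supported on elements of colour $a$. The sum of these disjointly supported vectors is $c(z)e$, which is zero because $z$ is null. Hence $c(z_0)=0$.
\end{proof}

\subsection{Random translates}
We shall use a standard bound for the von Neumann dimension.

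\begin{lemma}\label{lem:random}
Let a countable group $K$ act freely on a set $E$ with a finite set $E_0$ of orbit representatives, and by measure-preserving maps on a probability space $\Omega$. Let $\omega\mapsto\Sigma_\omega\subseteq E$ be measurable and equivariant. If $V\subseteq\ell^2E$ is a closed invariant subspace and the restriction $V\to\ell^2\Sigma_\omega$ is injective for all $\omega$, then
\[
 \dim_KV\le\sum_{e\in E_0}\mathbb P(e\in\Sigma_\omega).
\]
\end{lemma}
\begin{proof}
The bounded measurable equivariant families $(T_\omega)$ of operators on $\ell^2E$ form a von Neumann algebra, namely a matrix algebra over $L^\infty(\Omega)\rtimes K$, with trace $\sum_{e\in E_0}\int\langle T_\omega e,e\rangle\,\mathrm d\omega$. Let $P_V$ and $P_\Sigma$ be the projections onto $V$ and $\ell^2\Sigma_\omega$. The polar decomposition of $P_\Sigma P_V$ shows that $P_V$ is equivalent to a subprojection of $P_\Sigma$. Now take traces.
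\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:discrete}]
We prove both parts together, setting $\Lambda=K$ in part~(1). Fix $R$ and let $E=E_k(K,R)$. If $k>d/2$, let $Z\subseteq\ell^2E$ be the space of all cycles. If $k=d/2$, let $Z$ be the space of cycles lying in the closure of $\partial\,\ell^2E_{k+1}(\Lambda,R)$. Put
\[
 Z_{R'}=Z\cap\overline{\partial\,\ell^2E_{k+1}(K,R')}\qquad(R'\ge R),
\]
and let $V$ be the orthogonal complement of $\bigcup_{R'}Z_{R'}$ in $Z$. The submodule of $H_k(K;\cU(K))$ generated by $Z$ has dimension at most $\inf_{R'}(\dim_KZ-\dim_KZ_{R'})=\dim_KV$. As $R$ grows, these submodules exhaust the homology in part~(1) and the kernel in part~(2). It therefore suffices to show that $\dim_KV=0$.

Let $D$ be such that every point of $G$ is within distance $D$ of $\Gamma$. Take $w$ from Lemma~\ref{lem:fill} for the diameter $R+2D$. Let $m$ be arbitrary, and let $\Delta\subseteq\Gamma$ be the $\Gamma(m)$-invariant set of elements that are not $w$-deep. Give $\Omega=G/\Gamma(m)$ its $G$-invariant probability measure. For $\omega=g\Gamma(m)$, let $\Sigma_\omega\subseteq E$ consist of the tuples whose first vertex is within distance $R+D$ of $g\Delta$. This assignment is measurable and $K$-equivariant.

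We claim that if $z\in Z$ vanishes on $\Sigma_\omega$, then $z\in Z_{R'}$ for some $R'$. Choose nearest-point maps $p\colon\Lambda\to g\Gamma$ and $q\colon g\Gamma\to K$, and denote the induced chain maps by $p_*,q_*$. Since $p$ moves points by at most $D$, the map $p_*$ is local. Thus $z'=g^{-1}p_*z$ is a cycle in $\ell^2E_k(\Gamma,R+2D)$, and it is null in $\Gamma$ if $k=d/2$. Its vertices avoid $\Delta$, by the definition of $\Sigma_\omega$. Lemma~\ref{lem:fill} gives
\[
 p_*z=\partial y,\qquad y=g\,s_mz'.
\]
By locality of $s_m$, the chain $y$ is square-summable and is supported on tuples of bounded diameter at bounded distance from $K$. On such tuples $q_*$ is local, so $q_*p_*z=\partial q_*y$. Finally, $qp$ moves points of $K$ by at most $2D$, so the usual prism homotopy between $q_*p_*$ and the identity is local. Hence $z$ is the boundary of a chain in some $\ell^2E_{k+1}(K,R')$, as claimed.

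It follows that $V\to\ell^2\Sigma_\omega$ is injective for every $\omega$. We now estimate the probability that a given tuple lies in $\Sigma_\omega$. The ball of radius $R+D$ about its first vertex contains at most $C$ points of $g\Gamma$, where $C$ is independent of $g$ and $m$. As $\gamma$ runs over $\Gamma/\Gamma(m)\cong(\ZZ/m)^r$, each of these points lies in $g\gamma\Delta$ for a proportion at most $2rw/m$ of the choices. The right action of $\Gamma/\Gamma(m)$ on $\Omega$ preserves the measure, so the probability is at most $2Crw/m$. By Lemma~\ref{lem:random},
\[
 \dim_KV\le|K\backslash E|\cdot\frac{2Crw}{m}.
\]
None of $V$, $E$, $C$, $r$, $w$ depends on $m$, so $\dim_KV=0$.
\end{proof}

\section{Duality and hyperbolic manifolds}\label{sec:duality}

It remains to reach the degrees below the middle. For this we use the skew field version of Milnor's duality for infinite cyclic covers~\cite{milnor}.

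\begin{mainthm}
Let $M$ be a complete hyperbolic manifold of finite volume and dimension $d\ge3$, and let $n=\lfloor d/2\rfloor$. Then $b_i^{(2)}(\til M;\phi)=0$ for all $i\ne n$ and all nonzero $\phi\in H^1(M;\ZZ)$. If $d$ is odd, then $(-1)^n\chi^{(2)}(\til M;-)=b_n^{(2)}(\til M;-)$ is a polyhedral seminorm.
\end{mainthm}
\begin{proof}
After passing to a finite cover, we may assume that $M$ is orientable and that the linear group $\Lambda=\pi_1M$ satisfies the Atiyah conjecture. Replace $M$ by its compact core. Let $K=\ker\phi$ and $S=\bigoplus_{Kg}\cD(K)g\subseteq\cD(\Lambda)$. This is a skew Laurent polynomial ring over $\cD(K)$, hence a principal ideal domain, and it is preserved by the involution of $\cU(\Lambda)$. The modules
\[
 H_j:=H_j(M;S)=H_j(K;\cD(K))
\]
are finitely generated over $S$, and have dimension $b_j^{(2)}(K)$ over $\cD(K)$.

By Theorem~\ref{thm:discrete}(1), $H_j=0$ for $j>n$. If $d=2n$, then by Theorem~\ref{thm:discrete}(2) and (D1), the $S$-linear map $H_n\to H_n(\Lambda;\cD(\Lambda))$ is injective. So $H_n$ is torsion-free in this case, and hence free. In either parity, $H_j$ is free for all $j\ge d/2$.

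Consider the preimage of $\partial M$ in the infinite cyclic cover. Its components are aspherical and $\pi_1$-injective. Their fundamental groups are virtually abelian of rank at least $d-2\ge1$, so they are $L^2$-acyclic. Thus $H_*(\partial M;S)=0$, and Poincar\'e--Lefschetz duality identifies $H_i$ with $H^{d-i}(M;S)$, up to the involution. The universal coefficient theorem gives an exact sequence
\[
 0\to\Ext^1_S(H_{d-i-1},S)\to H^{d-i}(M;S)\to\Hom_S(H_{d-i},S)\to0.
\]
For $i<n$ we have $d-i-1\ge d/2$, so $H_{d-i-1}$ is free and $H_{d-i}=0$. Therefore $H_i=0$.

If $d$ is odd, then $b_j^{(2)}(\Lambda)=0$ for $j>n$ by Theorem~\ref{thm:discrete}(1). Duality gives the same for $j\le n$, since $\partial M$ is $L^2$-acyclic. Theorem~\ref{thm:seminorm} now yields the last assertion.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:symmetric}]
By Borel~\cite{borel}, the $L^2$-Betti numbers of a closed locally symmetric manifold of noncompact type vanish outside the middle dimension. Let $M$ be such a manifold, of dimension $2n+1$. As $\pi_1M$ is linear, each $b_i^{(2)}(\til M;-)$ is a seminorm by Theorem~\ref{thm:seminorm}.

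Passing to a finite cover, write $M=M_1\times M_2$, where $M_1$ is irreducible of dimension $2n_1+1$ and $M_2$ has dimension $2n_2\ge0$. By the triangle inequality, it suffices to prove the vanishing for nonzero classes pulled back from one factor. We use the K\"unneth formula for $L^2$-Betti numbers of groups, in which $0\cdot\infty=0$~\cite[Theorem~6.54]{lueck}.

If $\phi$ comes from $M_2$, then $\ker\phi$ has the $L^2$-acyclic direct factor $\pi_1M_1$, so it is $L^2$-acyclic. If $\phi$ comes from a class $\phi_1$ on $M_1$, then $M_1$ has rank one, since irreducible lattices of higher rank have finite abelianization~\cite{margulis}. Being of odd dimension, $M_1$ is real hyperbolic. By Theorem~\ref{thm:main}, the $L^2$-Betti numbers of $\ker\phi=\ker\phi_1\times\pi_1M_2$ vanish outside degree $n_1+n_2=n$.
\end{proof}

\begin{remark}
If a finite-volume hyperbolic $(2n+1)$-manifold fibers over the circle, then by Theorem~\ref{thm:main} the $L^2$-Betti numbers of the fiber are concentrated in degree $n$. In particular, its Euler characteristic $\chi$ satisfies $(-1)^n\chi\ge0$. Such fibrations exist in dimensions $5$ and $7$ by~\cite{imm,guo}.
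\end{remark}

We have not proved Conjecture~\ref{conj} for general aspherical manifolds. When the fundamental group is that of a compact special cube complex, Remark~\ref{rem:converse} and the duality argument above reduce it to the vanishing of ordinary $L^2$-Betti numbers of convex subgroups above the middle dimension. Our arguments also leave open whether the seminorm of Theorem~\ref{thm:main} is always a norm, as it is in dimension three.

\end{document}
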